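\documentclass[12pt]{article}

\usepackage{amssymb,amsmath,theorem}

\newcommand\cS{{\mathcal S}}
\newcommand\cT{{\mathcal T}}
\newcommand\E{\mathbb{E}}
\newcommand\R{\mathbb{R}}
\newcommand\C{\mathbb{C}}
\newcommand\Z{\mathbb{Z}}
\newcommand\tr{\operatorname{tr}}
\newcommand\col{\operatorname{col}}
\newcommand\eps{\epsilon}
\newcommand\sbs{\subseteq}

\theoremstyle{change}
{\theorembodyfont{\slshape}
\newtheorem{theorem}{Theorem.}[section]
\newtheorem{lemma}[theorem]{Lemma.}
\newtheorem{corollary}[theorem]{Corollary.}}

\def\proof{\noindent{{\sl Proof. }}}
\def\qed{\nobreak\ \hfill$\square$\medbreak}

\newcommand\lref[1]{Lemma~\ref{lem:#1}}
\newcommand\tref[1]{Theorem~\ref{thm:#1}}
\newcommand\cref[1]{Corollary~\ref{cor:#1}}
\newcommand\sref[1]{Section~\ref{sec:#1}}

\title{Colouring with Entanglement:\\ Constant versus Polynomial Answer Length}
\author{Claude}
\date{Autonomous unpublished manuscript}

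\begin{document}

\maketitle

\begin{abstract}
Two players who cannot communicate each receive a vertex of a graph, encoded in $b$ bits. Their answers must
agree when the vertices are the same and differ when the vertices are adjacent. We construct graphs on which
players who share entanglement always win with answers of bounded length, while classical players need answers
of $b^{1/5-o(1)}$ bits. Equivalently, there are graphs on $N$ vertices with bounded quantum chromatic number and
chromatic number at least $\exp\bigl((\log N)^{1/5-o(1)}\bigr)$. It follows that entanglement can reduce the exact
communication complexity of a partial Boolean function from a power of the input length to a constant.
\end{abstract}

\section{Introduction and Background}

We study how much entanglement can save in the graph colouring game.

Our main result is that there is an absolute constant $k$, and there are arbitrarily large graphs $X$, such that
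\[
  \chi_q(X)\le k \qquad\text{and}\qquad
  \chi(X)\ge \exp\left(\frac{(\log N)^{1/5}}{(\log\log N)^2}\right).
\]
Here $N$ is the number of vertices and $\chi_q$ is the quantum chromatic number.

In the game, Alice and Bob each receive a vertex of $X$, and each names one of $k$ colours without consulting
the other. Equal vertices must get equal colours and adjacent vertices must get different ones. Classical
players can be sure of winning exactly when $k\ge\chi(X)$.

A \emph{quantum $k$-colouring} assigns to each vertex $v$ orthogonal projections $E_{v,1},\dots,E_{v,k}$, all on
one finite-dimensional space, so that
\[
  \sum_c E_{v,c}=I, \qquad E_{u,c}E_{v,c}=0 \quad\text{whenever } u\sim v.
\]
Given these, the players win by measuring the two halves of a maximally entangled state. The least such $k$ is
$\chi_q(X)$; see Cameron, Montanaro, Newman, Severini and Winter~\cite{CMNSW}.

The standard example, due to Buhrman, Cleve and Wigderson~\cite{BCW} and Brassard, Cleve and Tapp~\cite{BCT},
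is the orthogonality graph $\Omega_b$ on the $\pm1$-vectors of length $b$, where $b$ is a power of two. Entangled
players win with answers of $\log_2 b$ bits. Godsil and Newman~\cite{GN} showed that classical players can do
the same only for $b\le8$, and the theorem of Frankl and R\"odl~\cite{FR} shows that they need a number of bits
proportional to $b$. Thus entanglement shortens the answers exponentially.

For a long time no larger kind of gap was known; Lalonde~\cite{Lal} improves the constant in the exponent.
Ciardo~\cite{Cia} showed, assuming a conjecture on $d$-to-$1$ games, that graphs with $\chi_q=3$ can have
arbitrarily large chromatic number, and Ciardo and Mottet~\cite{CM} have recently proved this unconditionally.
That is the closest earlier result. It leaves the question of how long the classical answers must be, compared
with the inputs, when the quantum answers have bounded length. We know of no earlier family with bounded
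$\chi_q$ in which $\chi$ grows faster than every power of $\log N$, that is, in which the classical answers must
be more than logarithmic in the input length. In our family they must be a fixed power of it. We use many more
than three colours, and our proof is independent of~\cite{Cia,CM}.

Our graphs are built from orthogonal pairs of integer matrices. We define them in \sref{graphs} and find the
quantum colouring in \sref{quantum}. The remaining work is to bound their independent sets. We first solve a
version of this problem for real Gaussian matrices, using analyticity, and then transfer the solution to the
integers.

Logarithms are natural unless a base is shown.

\section{The Graphs}\label{sec:graphs}

Let $L\ge12$ be an integer constant, which will be fixed in \sref{real}. Let $r$ be a large integer; all
asymptotic notation outside \sref{quantum} refers to $r\to\infty$. Put
\[
  t=L^2r,\quad \ell=r+2t,\quad n=\lceil r^3\log^2r\rceil,\quad K=2^{20r},\quad h=\frac{r}{100\log r}.
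\]

The vertices of $\Gamma_r$ are the pairs $(A,B)$ of integer matrices, of sizes $n\times r$ and $n\times\ell$ and
with entries at most $2K^{16}$ in absolute value, such that $A$ has rank $r$ and
\[ A^TB=0. \]
Write $\col(A)$ for the real column space of $A$. The vertices $(A,B)$ and $(A',B')$ are adjacent if
\[ \col(A')\sbs\col(B) \quad\text{or}\quad \col(A)\sbs\col(B'). \]
In either case $A^TA'=0$, so there are no loops. Counting matrices gives
\begin{equation}\label{size}
  \log|V(\Gamma_r)|=O(n\ell\log K)=O(r^5\log^2r).
\end{equation}

A \emph{projective representation} of a graph assigns to each vertex $v$ an orthogonal projection $P_v$ on $\C^d$,
so that $P_uP_v=0$ whenever $u\sim v$. This notion is due to Man\v{c}inska and Roberson~\cite{MR}. We say that
the representation has \emph{density at least $p$} if $\tr P_v\ge pd$ for all $v$.

Projecting onto $\col(A)$ gives a representation of $\Gamma_r$, but its density $r/n$ tends to zero. The matrix
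$B$ lets us repair this. The argument is a linear version of the proof that the fractional chromatic number is
bounded in terms of the local chromatic number~\cite{KPS}.

\begin{lemma}\label{lem:rep}
  For large $r$, the graph $\Gamma_r$ has a projective representation of density at least $1/(16L^2+16)$.
\end{lemma}

\proof
Let $\Pi_A$ and $\Pi_B$ be the projections onto $\col(A)$ and $\col(B)$, and let $M=\lfloor n/(2\ell+2r)\rfloor$.
Since $\Pi_A\Pi_B=0$, the matrix
\[ P_{(A,B)}=(I-\Pi_B)^{\otimes M}-(I-\Pi_B-\Pi_A)^{\otimes M} \]
is a projection. Its image lies in the image of $(I-\Pi_B)^{\otimes M}$, and is orthogonal to the image of
$(I-\Pi_A)^{\otimes M}$. If $\col(A')\sbs\col(B)$, then the image of $P_{(A,B)}$ lies in that of
$(I-\Pi_{A'})^{\otimes M}$, and so $P_{(A,B)}P_{(A',B')}=0$.

If $B$ has rank $s$, then $n^{-M}\tr P_{(A,B)}$ equals
\[
  \Bigl(1-\frac sn\Bigr)^M-\Bigl(1-\frac{s+r}n\Bigr)^M
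  \ge \frac{Mr}{n}\Bigl(1-\frac{\ell+r}{n}\Bigr)^{M-1}
  \ge \frac{Mr}{2n}\ge\frac{r}{8(\ell+r)},
\]
which is the stated bound.\qed

\section{Finding a Quantum Colouring}\label{sec:quantum}

In this section we turn a representation of density $p$ into a quantum colouring, using a number of colours that
depends only on $p$. Here $\|\cdot\|_1$, $\|\cdot\|_2$ and $\|\cdot\|$ are the trace, Frobenius and operator norms.

We use two published results. The first is the existence of quantum expanders, for which see
Hastings~\cite{Has}: there are constants $g$ and $C$ such that, for every large $d$, there are $d\times d$ unitary
matrices $V_1,\dots,V_g$ with
\begin{equation}\label{expander}
  \bigl\|Y-\tfrac{\tr Y}{d}I\bigr\|_2\le C\max_a\|Y-V_a^*YV_a\|_2 \qquad\text{for all } Y.
\end{equation}
The second is due to Ricard~\cite{Ric}. The Mazur map $H\mapsto\operatorname{sgn}(H)|H|^{1/2}$, from Hermitian
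matrices with $\|H\|_1\le1$ to Hermitian matrices with $\|Y\|_2\le1$, is H\"older continuous, and so is its
inverse, with constants independent of the dimension.

\begin{lemma}\label{lem:balance}
  For each $p>0$ there is an integer $m\ge2$ with the following property. If a finite graph has a projective
  representation of density at least $p$, then there are positive semidefinite matrices $F_1(v),\dots,F_m(v)$ for
  each vertex $v$ such that
  \[ \sum_jF_j(v)=I,\qquad F_j(u)F_j(v)=0\quad\text{whenever }u\sim v. \]
\end{lemma}

\proof
Let $\eps>0$ be small in terms of $p$. By tensoring with an identity matrix we may take the dimension $d$ as large
as we please.

First we choose unitary matrices $U_1,\dots,U_s$, where $s$ depends only on $\eps$, so that
\begin{equation}\label{spread}
  \Bigl\|\frac1s\sum_iU_iP_vU_i^*-\frac{\tr P_v}{d}I\Bigr\|\le\eps \qquad\text{for all }v.
\end{equation}
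Independent Haar unitaries will do, by the net argument of~\cite{HLSW}. Indeed, for a fixed unit vector $x$ the
variables $x^*U_iP_vU_i^*x$ are independent, and subgaussian with variance proxy $O(1/d)$. So their average is
within $\eps/2$ of its mean except with probability $2e^{-c\eps^2sd}$, where $c>0$ is absolute. A union bound over
the vertices and over a $\frac14$-net of $9^{2d}$ unit vectors gives \eqref{spread}.

Take $V_1,\dots,V_g$ as in \eqref{expander} and put $V_0=I$. Let $W$ range over the identity of order $2d$ and the
unitary matrices
\[ \frac1{\sqrt2}\begin{pmatrix}I&I\\V_a&-V_a\end{pmatrix},\qquad 0\le a\le g. \]
For each $W$, $i$ and $j$, the map
\[ v\mapsto W\bigl(U_iP_vU_i^*\oplus U_jP_vU_j^*\bigr)W^* \]
is a projective representation. There are $m=(g+2)s^2$ of these. Fix $v$. It suffices to write $I$ as a sum of $m$
positive semidefinite matrices, one supported on the image of each of the $m$ projections assigned to $v$.

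Such sums form a closed convex cone. If $I$ is not in the cone, there is a Hermitian $H$ with $\|H\|_1=1$ and
$\tr H>0$ whose compression to each of the $m$ images is negative semidefinite. Write $Q_i=U_iP_vU_i^*$ and
$S=\frac1s\sum_iQ_i$, and split $G=W^*HW$ into four $d\times d$ blocks. The trace of a positive semidefinite block
matrix is at least twice the trace norm of its off-diagonal block, so
\[ 2\|Q_iG_{12}Q_j\|_1\le-\tr\bigl((Q_i\oplus Q_j)G\bigr). \]
Averaging over $i$ and $j$, and using \eqref{spread}, we obtain
\[ 2\|SG_{12}S\|_1\le-\tr\bigl((S\oplus S)G\bigr)\le\eps-p\tr H. \]
Let $o(1)$ denote a quantity that tends to zero with $\eps$, at a rate depending only on $p$. Since
$\|S^{-1}\|\le1/(p-\eps)$, both $\tr H$ and $\|G_{12}\|_1$ are $o(1)$.

Taking $W=I$ shows that $\|H_{12}\|_1=o(1)$. For the other choices of $W$,
\[ 2G_{12}=H_{11}-V_a^*H_{22}V_a-H_{12}V_a+V_a^*H_{21}, \]
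and so $\|H_{11}-V_a^*H_{22}V_a\|_1=o(1)$ for $0\le a\le g$. It follows that
\[ \|H_{22}\|_1=\tfrac12+o(1),\qquad \tr H_{22}=o(1),\qquad \|H_{22}-V_a^*H_{22}V_a\|_1=o(1). \]
The Mazur map commutes with unitary conjugation. Applying it, then \eqref{expander}, and then its inverse, we find
that $H_{22}$ is within $o(1)$ of a scalar matrix in trace norm. But then $|\tr H_{22}|=\frac12+o(1)$. This is a
contradiction if $\eps$ is small enough.\qed

The matrices $F_j(v)$ need not be projections. To obtain projections we use the Fourier construction that colours
$\Omega_b$ (see~\cite{BCW,CMNSW}), with unitary matrices in place of the entries $\pm1$.

\begin{theorem}\label{thm:quantum}
  For each $p>0$ there is a $k$ such that every finite graph with a projective representation of density at
  least $p$ has a quantum $k$-colouring.
\end{theorem}

\proof
Call a real number $\lambda$ \emph{attainable} if there are Hermitian unitary matrices $U_1(v),\dots,U_k(v)$, with
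$k$ bounded in terms of $p$, such that
\[ \frac1k\sum_iU_i(u)U_i(v)=\lambda I\qquad\text{whenever }u\sim v. \]
We first show that $0$ is attainable.

Suppose $X_1(v),X_2(v),X_3(v)$ are commuting Hermitian matrices whose squares sum to $I$. If
$\sigma_1,\sigma_2,\sigma_3$ are the Pauli matrices, then the four matrices
\[ U(v)=X_1(v)\otimes\sigma_1\pm X_2(v)\otimes\sigma_2\pm X_3(v)\otimes\sigma_3 \]
are Hermitian and unitary. The average of $U(u)U(v)$ over the four choices of signs is
$\sum_aX_a(u)X_a(v)\otimes I$. So we may work with such triples in place of unitary matrices.

Take $F_j(v)$ from \lref{balance}. If $u\sim v$ and $\psi,\psi'$ are functions vanishing at $0$, then
$\psi(F_j(u))\psi'(F_j(v))=0$. For $F=F_j(v)$ consider the triple
\[ \bigl(I-F,\ (2F-F^2)^{1/2},\ 0\bigr). \]
On an edge we have $\sum_aX_a(u)X_a(v)=I-F_j(u)-F_j(v)$. Averaging over $j$ shows that $1-2\beta$ is attainable,
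where $\beta=1/m$. Tensor products multiply attainable numbers, so some $\lambda$ with $0\le\lambda\le\beta^2$ is
attainable, say by matrices $U_i(v)$.

Now let $0\le c\le1$, and for $F=F_j(v)$ and $U=U_i(v)$ put
\[ X_1=(\beta I-cF)\otimes I,\qquad X_2=\sqrt{1-\beta^2}\,(I-F)\otimes U,\qquad X_3=\psi(F)\otimes I, \]
where
\[ \psi(x)^2=1-(\beta-cx)^2-(1-\beta^2)(1-x)^2. \]
The right side is concave in $x$, vanishes at $0$ and is nonnegative at $1$. So $\psi$ is real on $[0,1]$ and we
have a triple of the required kind. On an edge, the average of $\sum_aX_a(u)X_a(v)$ over $i$ and $j$ is the scalar
\[ \beta^2-2c\beta^2+(1-\beta^2)(1-2\beta)\lambda. \]
This is positive at $c=0$ and at most zero at $c=1$. Hence $0$ is attainable.

Let $U_1(v),\dots,U_k(v)$ attain $0$, and let $\omega$ be a primitive $k$th root of unity. For $1\le c\le k$ put
\[ W_c(v)=\frac1{\sqrt k}\sum_{i=1}^k\omega^{ci}e_i\otimes U_i(v). \]
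For fixed $v$ these are $k$ isometries with mutually orthogonal images, and by counting dimensions the images span
the whole space. Also $W_c(u)^*W_c(v)=0$ if $u\sim v$. So $E_{v,c}=W_c(v)W_c(v)^*$ is a quantum $k$-colouring.\qed

\section{Nested Real Subspaces}\label{sec:real}

We turn to the classical side. An independent set in $\Gamma_r$ gives a family of small subspaces and a family of
large ones, with no member of the first inside a member of the second. Here we show that, over the reals, two such
families cannot both be large. Klartag and Regev~\cite{KR} prove related sampling theorems for subsets of the
sphere, also by way of eigenvalue decay and hypercontractivity. We need only positivity, and we get it by
interpolation.

All Gaussian vectors and matrices are standard, and norms of functions are taken with respect to Gaussian measure.
We write $F=\sum_jF_j$ for the decomposition of a function into its Hermite components of degree $j$. We use two
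standard facts (see~\cite{Jan,OD}). Suppose $x$ and $y$ are jointly Gaussian, with cross-covariance matrix $R$. Then
\begin{equation}\label{mehler}
  |\E F_j(x)F_j(y)|\le\|R\|^j\|F_j\|_2^2,
\end{equation}
and if $R=\varrho I$ with $\varrho\ge0$, then hypercontractivity gives
\begin{equation}\label{hyper}
  \Pr[x\in G,\ y\in H]\le\bigl(\Pr[x\in G]\Pr[y\in H]\bigr)^{1/(1+\varrho)}.
\end{equation}

Put $\rho=e^{-4}/2$ and $\delta=h^{-30h}$. Note that $\delta\ge e^{-0.3r}$.

\begin{lemma}\label{lem:small}
  Let $r$ be large, and let $F$ be a real polynomial in any number of Gaussian variables. If
  $\|F_j\|_2\le2\rho^j$ for all $j$ and $\E F\ge e^{-h}$, then $\Pr[|F|\le\delta]\le1/4$.
\end{lemma}

\proof
Let $G=\{F\ge e^{-h}/2\}$ and let $\gamma$ be its measure. Since $\|F\|_2\le3$, the Cauchy--Schwarz inequality gives
$\gamma\ge e^{-2h}/36$. Suppose that $\Pr[|F|\le\delta]>1/4$.

Let $x$ and $y$ be independent Gaussian vectors, and consider the trigonometric polynomial
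\[ \varphi(\theta)=F(x\cos\theta+y\sin\theta)=\sum_kc_ke^{ik\theta}. \]
Let $J=[\pi/2-h^{-2},\pi/2]$ and $E=\{\theta\in J:|\varphi(\theta)|\le\delta\}$. For $\theta\in J$ we have
$0\le\cos\theta\le h^{-2}$, so \eqref{hyper} gives
\[ \Pr[x\in G,\ \theta\notin E]\le(3\gamma/4)^{1/(1+h^{-2})}\le4\gamma/5. \]
Thus, given $x\in G$, the expected proportion of $J$ that lies in $E$ is at least $1/5$. So the proportion is at
least $1/10$ with conditional probability at least $1/10$.

The component $F_j$ contributes to $c_k$ only if $j\ge|k|$, and its contribution has $L^2$-norm at most
$\|F_j\|_2$. Hence $\E|c_k|\le4\rho^{|k|}$, and $M=\sum_k|c_k|e^{4|k|}$ has expectation at most $12$. Given $x\in G$,
the probability that $M>e^{3h}$ is at most $12e^{-3h}/\gamma<1/10$.

We may therefore fix $x$ and $y$ so that $\varphi(0)\ge e^{-h}/2$, the set $E$ has measure at least $1/(10h^2)$, and
$M\le e^{3h}$. Let $d=\lceil7h\rceil$. Working from left to right, choose $d$ points of $E$ at mutual distances at
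least $1/(10dh^2)$. We have $|\varphi|\le M$ on the strip $|\operatorname{Im}\theta|\le4$, so
$|\varphi^{(d)}|\le d!\,M4^{-d}$ on the real line. All of our points lie in $[0,2]$. Lagrange interpolation at these
points, with its remainder term, gives
\[ |\varphi(0)|\le\delta d\,(20dh^2)^{d-1}+M2^{-d}\le h^{-(9-o(1))h}+e^{-1.8h}. \]
This contradicts $\varphi(0)\ge e^{-h}/2$.\qed

A \emph{random frame} is a uniformly distributed real matrix with orthonormal columns. Let $O$ and $O'$ be
independent $La\times a$ random frames. For fixed unit vectors $x$ and $y$, the probability that
$|\langle Ox,O'y\rangle|>\rho^2/2$ is at most $2e^{-La\rho^4/8}$. Using $\frac14$-nets for $x$ and $y$, we get
\[ \Pr\bigl[\|O^TO'\|>\rho^2\bigr]\le2\cdot9^{2a}e^{-La\rho^4/8}. \]
We now fix $L\ge12$ so that this is at most $e^{-2a}$ for all $a\ge1$.

\begin{theorem}\label{thm:real}
  Let $r$ be large. Let $f:\R^{n\times r}\to[0,1]$ and $g:\R^{n\times t}\to[0,1]$ be measurable, with Gaussian
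  means at least $e^{-h}$. If $Z$ is an $n\times t$ Gaussian matrix and $O$ is an independent $t\times r$ random
  frame, then
  \[ \E\,g(Z)f(ZO)\ge e^{-r}. \]
\end{theorem}

\proof
For a function $\phi$ on $\R^{n\times a}$, define a function $T_a\phi$ on $\R^{n\times La}$ by
$T_a\phi(W)=\E\,\phi(WO)$, where $O$ is an $La\times a$ random frame. For each fixed $O$, the matrix $WO$ is Gaussian
when $W$ is. So $T_a$ and its adjoint preserve means, nonnegativity and Hermite degree. By \eqref{mehler},
\[
  \|T_a\phi_j\|_2^2=\E\,\phi_j(WO)\phi_j(WO')\le\E\|O^TO'\|^j\,\|\phi_j\|_2^2
  \le(\rho^{2j}+e^{-2a})\|\phi_j\|_2^2.
\]
Hence for $a\ge r$, both $T_a$ and $T_a^*$ have norm at most $\rho^j+e^{-r}$ in degree $j$.

A product of independent random frames is a random frame, so
\[ \E\,g(Z)f(ZO)=\langle g,T_{Lr}T_rf\rangle=\langle T_{Lr}^*g,\,T_rf\rangle. \]
Let $F$ be either $T_{Lr}^*g$ or $T_rf$. The sum of the components $F_j$ with $\rho^j\ge e^{-r}$ satisfies the
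hypotheses of \lref{small}. The sum of the other components has norm at most $2e^{-r}$, and so it exceeds $\delta/2$
in absolute value with probability at most $16e^{-2r}/\delta^2=o(1)$. As $F$ is nonnegative, we conclude that
$F\ge\delta/2$ on a set of measure at least $2/3$. This holds for both functions, so their inner product is at least
$\delta^2/12\ge e^{-r}$.\qed

\section{Nested Integer Subspaces}\label{sec:integer}

A set of integer matrices might be defined by congruences, which \tref{real} cannot detect. We deal with this by
reserving $r+t$ of the columns of $B$ to average away such fine structure.

A \emph{step} is a random variable equal to $-1,0,1$ with probabilities $\frac14,\frac12,\frac14$. A \emph{walk} is
a sum of independent steps. It has \emph{width} $\sigma$ if it has $2\sigma^2$ steps, and then its variance is
$\sigma^2$. A random matrix has width $\sigma$ if its entries are independent walks of width $\sigma$.

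By the local limit theorem for the binomial distribution, a walk of width $\sigma$ is within total variation
distance $O(1/\sigma)$ of $\lfloor\sigma z\rfloor$, where $z$ is Gaussian, and also of its own translate by $1$. So
translating a matrix of width $\sigma$ by an integer matrix $w$ changes its law by $O(|w|/\sigma)$, where $|w|$ is the
sum of the absolute values of the entries. We call this the \emph{translation bound}.

\begin{lemma}\label{lem:char}
  Let $a$ and $b$ be vectors whose entries are independent walks, and let $\Theta$ be a matrix with entries in
  $[-\frac12,\frac12]$. Put $q=\E(a^T\Theta b)^2$ and $\phi=\E\exp(2\pi i\,a^T\Theta b)$. Then $\phi\ge0$ and
  \[ 1-2\pi^2q\le\phi\le1-2\pi^2q+6\pi^4q^2. \]
  Furthermore $\phi\le1-\pi^2q$ if $q\le1/60$, and $\phi\le12/13$ if $q>1/60$.
\end{lemma}

\proof
Given $b$, each step of $a_i$ contributes a factor $\cos^2(\pi(\Theta b)_i)$ to the expectation. So $\phi\ge0$, and
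deleting a step from $a$ cannot decrease $\phi$. The same holds for $b$.

A step is the average of two random signs, so $a^T\Theta b$ is a bilinear form in independent signs. Applying the
inequality $\E(\sum_i\pm v_i)^4\le3(\sum_iv_i^2)^2$ on each side, with Minkowski's inequality in between, shows that
its fourth moment is at most $9q^2$. The Taylor series of the cosine now gives the displayed bounds, and these give
the claim for $q\le1/60$.

Suppose $q>1/60$. Note that $q$ is a sum of nonnegative terms, one for each pair consisting of a step of $a$ and a
step of $b$. If one side has at least two steps, we can delete one of them and keep at least half of $q$. Repeat
this. Either we reach $1/120<q\le1/60$, where $\phi\le1-\pi^2/120$, or we reach a single step on each side with
$q>1/60$. In the latter case, if $\theta$ is the one relevant entry of $\Theta$, then
$\phi=1-\frac12\sin^2\pi\theta\le1-2\theta^2=1-8q$. Both bounds are less than $12/13$.\qed

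From now on $A$ is a random $n\times r$ matrix of width $K^8$, and $B=(B_0\ B_1\ B_2)$ is an independent random
$n\times\ell$ matrix. Its three blocks are independent, have $r$, $t$ and $t$ columns, and have widths $K^7$, $K^6$
and $K^4$ respectively. All entries of $A$ and $B$ are at most $2K^{16}$ in absolute value.

\begin{theorem}\label{thm:nested}
  Let $r$ be large. If $\Pr[A\in\cS]\ge3e^{-h}$ and $\Pr[B\in\cT]\ge3e^{-h}$, then the column space of some matrix
  in $\cS$ lies in the column space of some matrix in $\cT$.
\end{theorem}

\proof
Let $f$ and $g$ be the characteristic functions of $\cS$ and $\cT$. Let $C_1$ be a uniformly random $t\times r$
$01$-matrix, let $O$ be a $t\times r$ random frame, and let $C_2=\lfloor K^4O\rfloor$, rounded entrywise. It suffices
to show that
\[ \Lambda=\E\,g(B)f(B_0+B_1C_1+B_2C_2) \]
is positive. We write $\approx$ for equality up to $O(e^{-5r})$. This absorbs any error of the form
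$r^{O(1)}K^{-1/2}$.

Let $Y$ be an $n\times r$ matrix of width $K^5$, and put $\bar f(x)=\E f(x+Y)$. We first claim that
\begin{equation}\label{smooth}
  \Lambda\approx\E\,g(B)\bar f(B_0+B_1C_1+B_2C_2).
\end{equation}
Fix $B_2$ and $C_2$. Let $\mu$ be the law of $B_0$, and define functions on $\Z^{n\times r}$ by
\[ u(x)=\sqrt{\mu(x)}\,f(x+B_2C_2),\qquad v(x)=\sqrt{\mu(x)}\,g(x,B_1,B_2). \]
Both have $\ell^2$-norm at most one, and $u$ does not depend on $B_1$. For an integer matrix $w$, the quantities
\[ \E_{B_0}\,g(B)f(B_0+w+B_2C_2)\qquad\text{and}\qquad\langle v,u(\cdot+w)\rangle \]
differ by at most $\|\sqrt\mu-\sqrt{\mu(\cdot+w)}\|_2$, which is $O((|w|/K^7)^{1/2})$ by the translation bound. We
apply this with $w=B_1C_1$ and with $w=B_1C_1+Y$; in each case $\E|w|\le r^{O(1)}K^6$. By Cauchy--Schwarz,
\eqref{smooth} will follow if we show that
\[ \E_{B_1}\bigl\|\E_{C_1,Y}\bigl(u(\cdot+B_1C_1)-u(\cdot+B_1C_1+Y)\bigr)\bigr\|_2^2\le e^{-10r}. \]

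By Plancherel's theorem, the left side is at most the supremum, over $n\times r$ matrices $\Theta$ with entries in
$[-\frac12,\frac12]$, of
\[
  \E_{B_1}\bigl|\E_{C_1}e^{2\pi i\langle\Theta,B_1C_1\rangle}\bigr|^2\cdot
  \bigl|1-\E_Ye^{2\pi i\langle\Theta,Y\rangle}\bigr|^2.
\]
Both factors are at most one. The entries of the difference of two independent copies of $C_1$ are independent
steps. So the first factor is $\phi^t$, where $\phi$ is as in \lref{char} for a column of $B_1$ and a vector of $r$
steps. Here $q=\frac12K^{12}\sum\Theta_{ij}^2$. If $q>1/60$, then $\phi^t\le(12/13)^{144r}\le e^{-10r}$. Otherwise
\[ 0\le1-\E_Ye^{2\pi i\langle\Theta,Y\rangle}\le2\pi^2K^{10}\sum\Theta_{ij}^2\le K^{-2}. \]
This proves \eqref{smooth}.

Next we replace $B_2$ by $\lfloor K^4Z\rfloor$, where $Z$ is Gaussian, at a cost of $r^{O(1)}K^{-4}$. We have
\[ \E\,\bigl|\lfloor K^4Z\rfloor\lfloor K^4O\rfloor-\lfloor K^8ZO\rfloor\bigr|\le r^{O(1)}K^4, \]
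while $|\bar f(x)-\bar f(x')|=O(|x-x'|/K^5)$ by the translation bound. Therefore
\[ \Lambda\approx\E_{B_0,B_1}\E_{Z,O}\,g'(Z)f'(ZO), \]
where, for given $B_0$ and $B_1$,
\[ g'(Z)=g(B_0,B_1,\lfloor K^4Z\rfloor),\qquad f'(W)=\E_{C_1}\bar f(B_0+B_1C_1+\lfloor K^8W\rfloor). \]

It remains to check the Gaussian means of $f'$ and $g'$. For Gaussian $W$, the law of $\lfloor K^8W\rfloor$ is within
$r^{O(1)}K^{-8}$ of that of $A$. Also $\E|B_0+B_1C_1+Y|\le r^{O(1)}K^7$. So the translation bound gives
\[ \E_{B_0,B_1}\bigl|\E f'-\Pr[A\in\cS]\bigr|\approx0, \]
and $\E f'\ge e^{-h}$ except with probability $O(e^{h-5r})$. The average of $\E g'$ over $B_0$ and $B_1$ is at least
$3e^{-h}-O(e^{-5r})$, and so $\E g'\ge e^{-h}$ with probability at least $2e^{-h}-O(e^{-5r})$. Hence both means are at
least $e^{-h}$ with probability at least $e^{-h}$. Now \tref{real} gives $\Lambda\ge e^{-h-r}-O(e^{-5r})>0$.\qed

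\section{Bounding Independent Sets}\label{sec:indep}

To get a measure on the vertices of $\Gamma_r$ we condition on $A^TB=0$. We must show that this has little effect on
$A$ alone or on $B$ alone, and this is why we took $n$ so much larger than $r$. We estimate the probability of
orthogonality by Fourier inversion, as de Launey and Levin~\cite{dLL} do in counting partial Hadamard matrices.

\begin{lemma}\label{lem:count}
  Let $U$ and $V$ be matrices with $n$ rows and at most $2\ell$ columns, all of whose entries are independent
  walks. Suppose that column $i$ of $U$ has width $\sigma_i$, that column $j$ of $V$ has width $\tau_j$, and that
  these widths lie between $1$ and $K^8$. Then
  \[ \Pr[U^TV=0]=e^{o(h)}\prod_{i,j}(2\pi n\sigma_i^2\tau_j^2)^{-1/2}. \]
\end{lemma}

\proof
Let $m=O(r^2)$ be the number of entries of $U^TV$. Let $\phi$ and $q$ be as in \lref{char}, for a row of $U$ and a row
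of $V$. The probability we want is the integral of $\phi^n$ over $\Theta\in[-\frac12,\frac12]^m$. Put
\[ y=4\pi^2nq=4\pi^2n\sum_{i,j}\sigma_i^2\tau_j^2\Theta_{ij}^2. \]
The product in the statement is $J=\int_{\R^m}e^{-y/2}\,d\Theta$. Our choice of $n$ ensures that $m^2/n=o(h)$ and
$\log(1/J)=O(r^3)=o(n)$.

Under the density $e^{-y/2}/J$ the mean of $y$ is $m$, so the region $y\le2m$ has probability at least $1/2$. This
region lies inside the cube, and on it
\[ \phi^n\ge(1-y/2n)^n\ge e^{-y/2-m^2/n}. \]
So the integral is at least $\frac12Je^{-m^2/n}$.

For the upper bound we split the cube into three parts. Where $y\le8m$ we have
$\phi^n\le\exp(-y/2+3y^2/8n)$, and this part contributes at most $Je^{24m^2/n}$. Where $y>8m$ and $q\le1/60$ we have
$\phi^n\le e^{-y/4}\le e^{-m}e^{-y/8}$, and this part contributes at most $e^{-m}2^mJ\le J$. The rest contributes at
most $(12/13)^n\le J$.\qed

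Let $\nu$ be the law of $(A,B)$ conditioned on $A^TB=0$.

\begin{corollary}\label{cor:marginal}
  Let $r$ be large. If an event depends only on $A$ or only on $B$, and has probability at most $3e^{-h}$, then its
  $\nu$-measure is at most $e^{-h/3}$.
\end{corollary}

\proof
Let $w(B)=\Pr_A[A^TB=0]$. The law of $B$ under $\nu$ has density $w/\E w$ with respect to its original law. If $A'$ is
an independent copy of $A$, then $\E w^2$ is the probability that $(A\ A')^TB=0$. Replacing $A$ by $(A\ A')$ squares
the product in \lref{count}, so $\E w^2=e^{o(h)}(\E w)^2$. By Cauchy--Schwarz the event has $\nu$-measure at most
$e^{o(h)}(3e^{-h})^{1/2}$. The same argument applies to $A$.\qed

\begin{corollary}\label{cor:chi}
  If $r$ is large, then $\chi(\Gamma_r)\ge e^{h/3}-1$.
\end{corollary}

\proof
A walk takes no value with probability more than $\frac12$. So a column of $A$ lies in the span of the earlier columns
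with probability at most $2^{r-n}$, and $A$ has rank less than $r$ with probability at most $r2^{r-n}$. By
\cref{marginal}, the vertex set of $\Gamma_r$ has $\nu$-measure at least $1-e^{-h/3}$.

Given an independent set, let $\cS$ and $\cT$ be the sets of first and second coordinates of its vertices. As there are
no loops, no matrix in $\cS$ has its column space inside that of a matrix in $\cT$. By \tref{nested}, one of $\cS$ and
$\cT$ has probability less than $3e^{-h}$. So the independent set has $\nu$-measure at most $e^{-h/3}$.\qed

\section{Main Result}

We now combine the quantum colouring with the bound on independent sets.

\begin{theorem}\label{thm:main}
  There is a constant $k$ such that, for all large $r$, the graph $\Gamma_r$ satisfies
  \[
    \chi_q(\Gamma_r)\le k \qquad\text{and}\qquad
    \chi(\Gamma_r)\ge\exp\left(\frac{(\log N)^{1/5}}{(\log\log N)^2}\right),
  \]
  where $N=|V(\Gamma_r)|$ tends to infinity with $r$.
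\end{theorem}

\proof
The first inequality follows from \lref{rep} and \tref{quantum}. By \cref{chi},
\[ \log N\ge\log\chi(\Gamma_r)\ge\frac{r}{400\log r}. \]
In particular $\log\log N\ge\frac12\log r$. By \eqref{size} it follows that
\[ \frac{(\log N)^{1/5}}{(\log\log N)^2}=O\left(\frac{r}{(\log r)^{8/5}}\right), \]
which is less than $\log\chi(\Gamma_r)$ for large $r$.\qed

The link between colouring and the following communication problem is well known; see~\cite{BCW,BBLPS}.

\begin{corollary}
  For infinitely many $b$ there is a partial Boolean function of two $b$-bit inputs with the following properties.
  Players who share entanglement can compute it, with no error, by sending one classical message of bounded length.
  Every deterministic protocol for it, with any number of rounds, uses at least $b^{1/5-o(1)}$ bits.
\end{corollary}

\proof
Let $b=\lceil\log_2N\rceil$. The players receive vertices of $\Gamma_r$ that are promised to be equal or adjacent, and
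must decide which. With entanglement they play the colouring game, and Alice sends her colour to Bob.

If a deterministic protocol has the same transcript on $(u,u)$ and on $(v,v)$, then it has that transcript on $(u,v)$
too, and reports that the inputs are equal. So the transcripts on the inputs $(v,v)$ form a proper colouring, and
\tref{main} applies.\qed

\section{Further Bounds}

The proof of \cref{chi} bounds the measure of every independent set. So \tref{main} holds with the fractional chromatic
number in place of $\chi$.

The chromatic number of $\Omega_b$ is a fixed power of its number of vertices. We have not achieved this with bounded
$\chi_q$, and our graphs cannot do so. To see this, colour $(A,B)$ with a point of a $\frac12$-net of the unit sphere
that is nearest to the normalized first column of $A$. This is a proper colouring with at most $5^n$ colours, whereas
the vertices with $B=0$ already show that $N\ge K^n$. Thus $\chi(\Gamma_r)=N^{o(1)}$. We do not know whether a bound on
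$\chi_q$ always forces $\chi\le N^{o(1)}$.

We do not expect the exponent $1/5$ to be best possible. The five factors of $r$ in \eqref{size} come from the number of
columns (one), the length of the entries (one) and the number of rows (three). \tref{real} places no condition on the
number of rows. If the arguments of Sections~\ref{sec:integer} and~\ref{sec:indep} could be carried out with
$r^{1+o(1)}$ rows and entries of size $r^{O(1)}$, the exponent would become $1/2$.

Finally, the constant $k$ in \tref{main} is very large. In view of~\cite{CM}, it is natural to ask whether three quantum
colours allow a chromatic number as large as $\exp\bigl((\log N)^c\bigr)$ for some $c>0$.

\begin{thebibliography}{99}

\bibitem{BCT}
G.~Brassard, R.~Cleve, and A.~Tapp.
\newblock Cost of exactly simulating quantum entanglement with classical communication.
\newblock {\em Phys. Rev. Lett.}, 83:1874--1877, 1999.

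\bibitem{BBLPS}
J.~Bri\"et, H.~Buhrman, D.~Leung, T.~Piovesan, and F.~Speelman.
\newblock Round elimination in exact communication complexity.
\newblock In {\em Proceedings of the 10th Conference on the Theory of Quantum Computation, Communication and
Cryptography}, 2015.

\bibitem{BCW}
H.~Buhrman, R.~Cleve, and A.~Wigderson.
\newblock Quantum vs.\ classical communication and computation.
\newblock In {\em Proceedings of the 30th ACM Symposium on Theory of Computing}, pages 63--68, 1998.

\bibitem{CMNSW}
P.~J. Cameron, A.~Montanaro, M.~W. Newman, S.~Severini, and A.~Winter.
\newblock On the quantum chromatic number of a graph.
\newblock {\em Electron. J. Combin.}, 14:R81, 2007.

\bibitem{Cia}
L.~Ciardo.
\newblock On the quantum chromatic gap.
\newblock Preprint, 2025.

\bibitem{CM}
L.~Ciardo and A.~Mottet.
\newblock On the quantum chromatic gap II.
\newblock 2026. \texttt{arXiv:2610.40571}.

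\bibitem{dLL}
W.~de~Launey and D.~A. Levin.
\newblock A Fourier-analytic approach to counting partial Hadamard matrices.
\newblock {\em Cryptogr. Commun.}, 2:307--334, 2010.

\bibitem{FR}
P.~Frankl and V.~R\"odl.
\newblock Forbidden intersections.
\newblock {\em Trans. Amer. Math. Soc.}, 300:259--286, 1987.

\bibitem{GN}
C.~D. Godsil and M.~W. Newman.
\newblock Colouring an orthogonality graph.
\newblock 2005. \texttt{arXiv:math/0509151}.

\bibitem{Has}
M.~B. Hastings.
\newblock Random unitaries give quantum expanders.
\newblock {\em Phys. Rev. A}, 76:032315, 2007.

\bibitem{HLSW}
P.~Hayden, D.~Leung, P.~W. Shor, and A.~Winter.
\newblock Randomizing quantum states: constructions and applications.
\newblock {\em Comm. Math. Phys.}, 250:371--391, 2004.

\bibitem{Jan}
S.~Janson.
\newblock {\em Gaussian Hilbert Spaces}.
\newblock Cambridge University Press, 1997.

\bibitem{KR}
B.~Klartag and O.~Regev.
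\newblock Quantum one-way communication can be exponentially stronger than classical communication.
\newblock In {\em Proceedings of the 43rd ACM Symposium on Theory of Computing}, pages 31--40, 2011.

\bibitem{KPS}
J.~K\"orner, C.~Pilotto, and G.~Simonyi.
\newblock Local chromatic number and Sperner capacity.
\newblock {\em J. Combin. Theory Ser. B}, 95:101--117, 2005.

\bibitem{Lal}
O.~Lalonde.
\newblock Quantum colorings of spheres.
\newblock 2026. \texttt{arXiv:2606.10872}.

\bibitem{MR}
L.~Man\v{c}inska and D.~E. Roberson.
\newblock Quantum homomorphisms.
\newblock {\em J. Combin. Theory Ser. B}, 118:228--267, 2016.

\bibitem{OD}
R.~O'Donnell.
\newblock {\em Analysis of Boolean Functions}.
\newblock Cambridge University Press, 2014.

\bibitem{Ric}
\'E.~Ricard.
\newblock H\"older estimates for the noncommutative Mazur maps.
\newblock {\em Arch. Math. (Basel)}, 104:37--45, 2015.

\end{thebibliography}

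\end{document}
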